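\documentclass{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{exam}[prop]{Example}
\newtheorem{rema}[prop]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Stability and topology of minimal surfaces in $\RR^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study complete oriented minimal surfaces in $\RR^4$, with no assumption on their conformal type, area growth or curvature. We prove that a stable surface of finite topology is a holomorphic curve for some orthogonal complex structure. This removes the parabolicity hypothesis from Micallef's theorem of 1984 for all surfaces of finite topology, and more generally for all surfaces with an annular end. For a surface that is not holomorphic, we bound the Morse index from below by a quarter of the number of annular ends. If such a surface has finite topology, its index is finite exactly when its total curvature is finite. We also prove that covering stable surfaces of arbitrary topology are holomorphic.
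\end{abstract}

\maketitle

\section{Introduction}

Let $F:\Sigma\to\RR^4$ be a minimal immersion of a connected oriented surface. The second variation of area in the direction of a compactly supported normal field $s$ is
\[Q(s,s)=\int_\Sigma |(ds)^\perp|^2-|(ds)^\top|^2 .\]
The Morse index of an open set $\Omega\subset\Sigma$ is the supremum of the dimensions of the spaces of normal fields, compactly supported in $\Omega$, on which $Q$ is negative definite. The set $\Omega$ is stable if its index is zero. We call $\Sigma$ \emph{holomorphic} if $F$ is a holomorphic map for some orthogonal complex structure on $\RR^4$, inducing either orientation. A holomorphic surface is calibrated, and hence stable.

In $\RR^3$, the plane is the only complete oriented stable minimal surface, by the theorem of Fischer-Colbrie--Schoen \cite{FCS}, do Carmo--Peng \cite{dCP} and Pogorelov \cite{Po}. Fischer-Colbrie \cite{FC} and Gulliver \cite{Gu} then showed that finite index is equivalent to finite total curvature. Neither result assumes anything about the conformal type. When the index is finite, it bounds the genus and the number of ends linearly \cite{Ros,CMa}.

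Much less is known in codimension two. The Jacobi operator is now a system, so stability does not produce a positive solution and need not pass to covers. The basic result is due to Micallef \cite{Mi}: a complete oriented stable minimal surface in $\RR^4$ is holomorphic if it is \emph{parabolic}. It has been an open problem since then whether parabolicity is needed. To our knowledge this was open even for a disc. The results that we know beyond the parabolic case restrict the Gauss map, see \cite{Mi,Sh}. The recent Bernstein theorem of Colding and Minicozzi for stable surfaces of sublinear growth proceeds by establishing parabolicity, see \cite{CMi}. In high codimension the conclusion fails even under finite total curvature \cite{AMP}. There Fraser and Schoen \cite{FS} recovered it for genus one and finite total curvature, assuming that all finite covers are stable.

A way to test stability on a nonparabolic surface without a positive solution was found by Ros \cite{Ros}, who used the Euclidean components of an $L^2$ harmonic one-form. Savo \cite{Savo} extended these test functions to hypersurfaces of spheres. Li \cite{Li} used them to bound the number of ends of a minimal hypersurface in $\RR^n$ by its index and nullity; see \cite{CG} for a recent refinement. In Li's argument the ends produce harmonic forms, and each form is paired with a parallel frame. The resulting second variations add up to zero. A count of linear conditions then reduces the problem to a rigidity statement.

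In this paper we carry Li's scheme over to codimension two. We replace harmonic one-forms by their square roots, which are holomorphic spinors, and we produce these spinors by the duality method of H\"ormander \cite{Ho}. An \emph{annular end} of $\Sigma$ is a closed subset diffeomorphic to $S^1\times[0,\infty)$.

\begin{theo}\label{stable}
A complete connected oriented stable minimal surface of finite topology in $\RR^4$ is holomorphic. The same is true if finite topology is replaced by the existence of one annular end. In particular, it is true for surfaces with finite genus and countably many ends.
\end{theo}

This is the case of index zero of the following estimate. Parabolic ends are defined in Section \ref{spinors}. Every end of a parabolic surface is parabolic, so the estimate also contains Micallef's theorem.

\begin{theo}\label{main}
Let $\Sigma$ be a complete connected oriented minimal surface in $\RR^4$ which is not holomorphic.
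\begin{enumerate}
\item If $\Sigma$ has a nonparabolic annular end, or carries a nonconstant bounded holomorphic function, then $\ind(\Sigma)=\infty$.
\item If $\Sigma$ has $k$ pairwise disjoint ends, each of which is annular or parabolic, then
\[\ind(\Sigma)\ge \frac k4 .\]
\end{enumerate}
\end{theo}

The same method gives a version of the theorem of Fischer-Colbrie and Gulliver.

\begin{theo}\label{finite}
Let $\Sigma$ be a complete connected oriented minimal surface in $\RR^4$ with finite genus and countably many ends. Then $\Sigma$ has finite index if and only if it is holomorphic or has finite total curvature.
\end{theo}

\begin{exam}
The two alternatives in Theorem \ref{finite} are distinct, and nonparabolic stable surfaces do occur. The curve $w=e^z$ in $\CC^2$ is stable and has infinite total curvature. Jones \cite{Jo} constructed a complete bounded holomorphic immersion of the disc in $\CC^2$. It is stable and not parabolic.
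\end{exam}

We give two applications. The first one needs no topological hypothesis. Following \cite{FS}, we call $\Sigma$ \emph{covering stable} if $\Sigma$ and all its finite covers are stable.

\begin{coro}\label{covering}
Every complete connected oriented covering stable minimal surface in $\RR^4$ is holomorphic. In particular, a complete connected surface calibrated by any smooth closed two-form of comass at most one is holomorphic.
\end{coro}

The second application is local. The Gauss curvature of a minimal surface in $\RR^4$ splits as $K=-\kappa_+-\kappa_-$, where $\kappa_\pm\ge0$ are the suitably normalized Jacobians of the two components of the Gauss map. The surface is holomorphic exactly when $\kappa_+\kappa_-\equiv0$. Let $A$ denote the second fundamental form.

\begin{coro}\label{discs}
For every $\epsilon>0$ there is $R>0$ with the following property. Let $\Sigma$ be a simply connected stable minimal surface in $\RR^4$, not necessarily complete. If the intrinsic ball $B_R(p)$ has compact closure and $|A|\le1$ on it, then $\kappa_+(p)\kappa_-(p)\le\epsilon$.
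\end{coro}

We do not settle Micallef's problem for every surface of infinite topology. By Theorem \ref{main}, a counterexample would have no annular end, no parabolic end and no nonconstant bounded holomorphic function. By Corollary \ref{covering}, it would have an unstable finite cover. We do not know whether such a surface exists. We also do not expect the constant $1/4$ to be optimal.

\section{The second variation of minimal surfaces in $\RR^4$}

We write $z=x+iy$ for a local holomorphic coordinate on $\Sigma$, and $\ip{\cdot,\cdot}$ for the Hermitian product on $\CC^4$ or $\CC^2$, linear in the first variable. Let $N\subset\Sigma\times\CC^4$ be the complexified normal bundle. We extend $Q$ to a Hermitian form on compactly supported sections of $N$. Its index over $\CC$ is the Morse index. We begin with a classical identity.

\begin{lemm}[\cite{Mi}]\label{micallef}
For compactly supported sections $s,t$ of $N$,
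\[Q(s,t)=4\int_\Sigma \left(\ip{s_{\bar z}^\perp,t_{\bar z}^\perp}-\ip{s_z^\top,t_z^\top}\right)dx\,dy .\]
\end{lemm}

\begin{proof}
By polarization we may take $s=t$. We have
\[Q(s,s)=2\int\left(|s_z^\perp|^2+|s_{\bar z}^\perp|^2-|s_z^\top|^2-|s_{\bar z}^\top|^2\right)dx\,dy.\]
Stokes' theorem, applied to the $\CC^4$-valued function $s$, gives $\int|s_z|^2dx\,dy=\int|s_{\bar z}|^2dx\,dy$. Hence $|s_z^\perp|^2-|s_{\bar z}^\top|^2$ and $|s_{\bar z}^\perp|^2-|s_z^\top|^2$ have the same integral.
\end{proof}

Next we recall the splitting of the Gauss map \cite{HO}. Identify $\CC^4$ isometrically with the space $\CC^2\otimes\CC^2$ of $2\times2$ matrices by
\[a\longmapsto\frac1{\sqrt2}\begin{pmatrix}a_1+ia_2&a_3+ia_4\\-a_3+ia_4&a_1-ia_2\end{pmatrix}.\]
The determinant of this matrix is $\frac12\sum a_i^2$. Complex conjugation on $\CC^4$ becomes $j\otimes j$, where $j(u_1,u_2)=(-\bar u_2,\bar u_1)$. Note that $\ip{c,ju}=\det(u,c)$ for $u,c\in\CC^2$.

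The vector $F_z$ is holomorphic, null and nonzero. So locally
\[F_z=X\otimes Y,\qquad dA=2|X|^2|Y|^2\,dx\,dy,\]
where $X$ and $Y$ are nowhere vanishing holomorphic maps to $\CC^2$. The lines $L_+=\CC X$ and $L_-=\CC Y$ are globally defined holomorphic maps $\Sigma\to\CC P^1$. Put
\[u=\frac X{|X|},\quad v=\frac Y{|Y|},\quad \alpha=\ip{u_z,ju}=\frac{\det(X,X_z)}{|X|^2},\quad \beta=\ip{v_z,jv}=\frac{\det(Y,Y_z)}{|Y|^2}.\]
The complexified tangent plane has the unitary basis $u\otimes v$, $ju\otimes jv$. Therefore $N=N_+\oplus N_-$, where the line bundles $N_\pm$ are spanned by the unit vectors
\[e_+=ju\otimes v,\qquad e_-=u\otimes jv .\]

\begin{lemm}\label{calculation}
With this notation:
\begin{enumerate}
\item The normal part of a derivative of a section of $N_\pm$ lies in $N_\pm$.
\item $(ae_++be_-)_z^\top=(a\beta+b\alpha)\,ju\otimes jv$ for all functions $a,b$.
\item $K=-\kappa_+-\kappa_-$, where $\kappa_+dA=2|\alpha|^2dx\,dy$ and $\kappa_-dA=2|\beta|^2dx\,dy$.
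\item $\Sigma$ is holomorphic if and only if $L_+$ or $L_-$ is constant. Otherwise the complement of the set
\[U=\{\alpha\beta\ne0\}\]
is closed and discrete in $\Sigma$.
\end{enumerate}
\end{lemm}

\begin{proof}
A derivative of $ju\otimes v$ changes one factor at a time, so it has no component along $u\otimes jv$. This and its symmetric counterpart give (1).

Since $X$ is holomorphic, $u_{\bar z}$ is a multiple of $u$. Hence $\ip{(ju)_z,u}=-\ip{ju,u_{\bar z}}=0$, and $(e_+)_z^\top=\beta\,ju\otimes jv$. In the same way $(e_-)_z^\top=\alpha\,ju\otimes jv$. This proves (2).

Item (3) follows from $K\,dA=-2\partial_z\partial_{\bar z}\log(|X|^2|Y|^2)\,dx\,dy$ and $\partial_z\partial_{\bar z}\log|X|^2=|\alpha|^2$, with the same formula for $Y$ and $\beta$.

The $i$-eigenspaces of orthogonal complex structures on $\RR^4$ are the two-dimensional isotropic subspaces of $\CC^4$. These are the spaces $\ell\otimes\CC^2$ and $\CC^2\otimes\ell$, with $\ell\subset\CC^2$ a line. This gives the first claim of (4). The second holds because $\alpha$ and $\beta$ vanish exactly at the critical points of $L_+$ and $L_-$.
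\end{proof}

\section{The space of holomorphic spinors on $\Sigma$}\label{spinors}

Throughout this section $\Sigma$ is complete and not holomorphic. Every statement has a counterpart in which the signs $+$ and $-$ are exchanged, with the same proof, and we use both versions.

Let $S_\pm=L_\pm^\perp\subset\Sigma\times\CC^2$. We call the sections of these line bundles \emph{spinors}. For a section $\sigma$ of $S_+$, let $D\sigma$ be the $S_+$-component of $\sigma_{\bar z}$, and put
\[\dbar\sigma=D\sigma\,d\bar z,\qquad \cE(\sigma)=\int|D\sigma|^2\,dx\,dy .\]
Neither expression depends on the coordinate. We represent a section $\sigma$ of $S_+$ and a section $\tau$ of $S_-$ by the local functions
\[f=\det(X,\sigma),\qquad h=\det(Y,\tau).\]
Then $D\sigma$ is represented by $f_{\bar z}$. So $\sigma$ is holomorphic, meaning $\dbar\sigma=0$, exactly when $f$ is holomorphic. For example, for $c\in\CC^2$ the orthogonal projection $c_+$ of $c$ to $S_+$ is represented by $\det(X,c)$. It is a bounded holomorphic spinor, and it vanishes at the points where $c\in L_+$.

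The one-form $fh\,dz$ is globally defined, because it depends on $X$, $Y$ and $z$ only through $X\otimes Y\,dz=\partial F$. Thus $S_+\otimes S_-$ is the canonical bundle of $\Sigma$. For a compactly supported $S_-$-valued $(0,1)$-form $\phi=\phi_0\,d\bar z$, we can therefore define
\[[\sigma,\phi]=\int_\Sigma f\,\det(Y,\phi_0)\,dx\,dy .\]
The equation $\dbar\tau=\phi$ holds weakly in an open set $\Omega$ if and only if
\begin{equation}\label{weak}
[\sigma,\phi]=-\int_\Omega f_{\bar z}\,h\,dx\,dy\qquad\text{for all }\sigma\in C_c^\infty(\Omega,S_+).
\end{equation}
The norms are given by
\begin{equation}\label{norms}
|\sigma|=\frac{|f|}{|X|},\qquad |D\sigma|=\frac{|f_{\bar z}|}{|X|},\qquad |\tau|^2dA=2|h|^2|X|^2\,dx\,dy .
\end{equation}
Hence the right side of \eqref{weak} identifies the dual of the space of square integrable $S_+$-valued $(0,1)$-forms on $\Omega$ with $L^2(\Omega,S_-)$. Here and below, $L^2$ refers to the induced area element $dA$. This exact duality is what will allow us to use the completeness of $\Sigma$.

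We now define the test sections. Let $c^1,c^2$ be the standard basis of $\CC^2$. For a section $\sigma$ of $S_+$, set
\[s_k(\sigma)=(\sigma\otimes c^k)^\perp=\ip{c^k,v}\,\sigma\otimes v,\qquad k=1,2 .\]
These are sections of $N_+$. They play the role of the components of $\nu\wedge\omega$ in \cite{Savo,Li}. When $\sigma$ is a cutoff of some $c_+$, they are the sections used in \cite{Mi}.

\begin{lemm}\label{trace}
For every $\sigma\in C_c^\infty(\Sigma,S_+)$, with $s_k=s_k(\sigma)$,
\[Q(s_1,s_1)+Q(s_2,s_2)=4\,\cE(\sigma).\]
\end{lemm}

\begin{proof}
We have $\ip{c,v}v=c-\ip{c,jv}jv$ and $\ip{(jv)_{\bar z},v}=-\bar\beta$. So the $v$-component of $(\ip{c,v}v)_{\bar z}$ is $\bar\beta\ip{c,jv}$. With Lemma \ref{calculation} this gives
\begin{align*}
(s_k)_{\bar z}^\perp&=\left(\ip{c^k,v}D\sigma+\bar\beta\ip{c^k,jv}\sigma\right)\otimes v,\\
|(s_k)_z^\top|^2&=|\beta|^2\,|\ip{c^k,v}|^2\,|\sigma|^2 .
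\end{align*}
Since $v,jv$ is a unitary basis of $\CC^2$, summing over $k$ yields
\[\sum_k|(s_k)_{\bar z}^\perp|^2=|D\sigma|^2+|\beta|^2|\sigma|^2,\qquad \sum_k|(s_k)_z^\top|^2=|\beta|^2|\sigma|^2 .\]
Now apply Lemma \ref{micallef}.
\end{proof}

To apply this identity to spinors without compact support, we make a definition.

\begin{defi}
A smooth spinor $\sigma$ on an open set $\Omega$, with $\cE(\sigma)<\infty$, is \emph{admissible in $\Omega$} if there are spinors $\sigma_n\in C_c^\infty(\Omega)$ with two properties: $\cE(\sigma_n-\sigma)\to0$, and on each compact subset of $\Omega$ we have $\sigma_n=\sigma$ for all large $n$.
\end{defi}

The admissible spinors form a vector space. By an \emph{end} we mean the closure of a component, not relatively compact, of the complement of a smooth compact domain. An end $E$ is \emph{parabolic} if there are functions $\eta_n\in C_c^\infty(\Sigma)$, equal to $1$ on any given compact set for large $n$, such that $\int_E|\nabla\eta_n|^2\to0$.

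\begin{lemm}\label{cutoff}
Let $\sigma$ be a smooth spinor on $\Sigma$ with support in $\Omega$, such that $\dbar\sigma$ has compact support. Suppose either that $\sigma\in L^2$, or that $\sigma$ is bounded and supported in a parabolic end. Then $\sigma$ is admissible in $\Omega$.
\end{lemm}

\begin{proof}
If $\eta\in C_c^\infty(\Sigma)$ equals $1$ on the support of $\dbar\sigma$, then $\eta\sigma\in C_c^\infty(\Omega)$ and
\[\cE(\eta\sigma-\sigma)=\frac14\int_\Sigma|\nabla\eta|^2|\sigma|^2\,dA .\]
In the first case, completeness gives an exhausting sequence of cutoffs with $\sup|\nabla\eta_n|\to0$. In the second case, use the cutoffs from the definition of a parabolic end.
\end{proof}

The next proposition is a quantitative form of the rigidity step. It is the only place where we use the assumption that $\Sigma$ is not holomorphic.

\begin{prop}\label{rigidity}
Let $\Omega\subset\Sigma$ be an open set of finite index $I$. There are smooth $S_-$-valued $(0,1)$-forms $\psi_1,\dots,\psi_{2I}$, compactly supported in $\Omega$, with the following property. For every smooth $S_-$-valued $(0,1)$-form $\phi$ compactly supported in $\Omega\cap U$, there is a constant $C$ such that
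\begin{equation}\label{estimate}
|[\sigma,\phi]|^2\le C\,\cE(\sigma)
\end{equation}
for all sections $\sigma$ of $S_+$ that are admissible in $\Omega$ and satisfy
\begin{equation}\label{system}
[\sigma,\psi_1]=\dots=[\sigma,\psi_{2I}]=0 .
\end{equation}
\end{prop}

\begin{proof}
Choose a subspace $V\subset C_c^\infty(\Omega,N)$ of dimension $I$ on which $Q$ is negative definite. Let $W$ be its $Q$-orthogonal complement. Then $C_c^\infty(\Omega,N)=V\oplus W$, and $Q\ge0$ on $W$ because $I$ is the index.

Let $t$ run through a basis of $V$. Integration by parts shows that each of the $2I$ functionals $\sigma\mapsto Q(s_k(\sigma),t)$ has the form $[\sigma,\psi]$, with $\psi$ smooth and compactly supported in $\Omega$. These are the forms $\psi_m$. For compactly supported $\sigma$, the system \eqref{system} says that $s_1(\sigma)$ and $s_2(\sigma)$ lie in $W$.

By the definition of admissibility, it suffices to prove \eqref{estimate} for $\sigma\in C_c^\infty(\Omega)$. By a partition of unity, we may also assume that $\phi$ is supported in a coordinate disc in $\Omega\cap U$ on which $X$ and $Y$ are defined. In this disc $s_k(\sigma)=|X|^{-1}f\ip{c^k,v}e_+$. For a smooth function $b$ with compact support in the disc, put $t_k=b\ip{c^k,v}e_-$. Lemma \ref{micallef} and Lemma \ref{calculation}(1),(2) give
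\[\sum_kQ(s_k(\sigma),t_k)=-4\int\frac{f}{|X|}\,\beta\,\bar\alpha\,\bar b\;dx\,dy .\]
Since $\alpha\beta\ne0$ on the disc, we can choose $b$ so that the right side equals $[\sigma,\phi]$ for every $\sigma$.

Let $t_k'$ be the $W$-component of $t_k$. If $\sigma$ satisfies \eqref{system}, then $Q(s_k(\sigma),t_k)=Q(s_k(\sigma),t_k')$. The Cauchy--Schwarz inequality on $W$ and Lemma \ref{trace} now give
\[|[\sigma,\phi]|^2\le 4\,\cE(\sigma)\sum_kQ(t_k',t_k').\qedhere\]
\end{proof}

The estimate limits the supply of holomorphic spinors. By duality, it also produces spinors of the opposite sign.

\begin{prop}\label{consequences}
Let $\Omega\subset\Sigma$ be an open set of finite index $I$.
\begin{enumerate}
\item The holomorphic sections of $S_+$ that are admissible in $\Omega$ form a space of dimension at most $2I$.
\item Let $\phi_1,\dots,\phi_k$ be smooth $S_-$-valued $(0,1)$-forms, compactly supported in $\Omega\cap U$. There is a subspace of $\CC^k$, of dimension at least $k-2I$, such that for each $a$ in it the equation $\dbar\tau=\sum a_i\phi_i$ has a smooth solution $\tau\in L^2(\Omega,S_-)$.
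\item There is a nonzero meromorphic section of $S_-$ on $\Omega$ which has finitely many poles, all simple, and is square integrable outside any neighborhood of its poles.
\item Suppose that $I=0$, and let $B$ be an open neighborhood of a point $p\in\Omega\cap U$. There is a constant $C$ such that $|\sigma(p)|^2\le C\,\cE(\sigma)$ for every section $\sigma$ of $S_+$ that is admissible in $\Omega$ and holomorphic in $B\cap\Omega$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Suppose that such a section satisfies the $2I$ conditions \eqref{system}. By \eqref{estimate} it vanishes on $\Omega\cap U$, which is dense in $\Omega$.

(2) Let $\mathcal D$ be the space of $\sigma\in C_c^\infty(\Omega,S_+)$ that satisfy \eqref{system}. By \eqref{estimate}, the rule $\dbar\sigma\mapsto[\sigma,\phi_i]$ is a well defined functional on $\dbar\mathcal D$, bounded in the $L^2$ norm. By the Hahn--Banach theorem and \eqref{norms}, there is $\tau_i\in L^2(\Omega,S_-)$, represented by $h_i$, such that the functional
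\[\sigma\longmapsto[\sigma,\phi_i]+\int_\Omega f_{\bar z}\,h_i\,dx\,dy\]
vanishes on $\mathcal D$. This functional on $C_c^\infty(\Omega,S_+)$ is then a linear combination of the functionals $[\,\cdot\,,\psi_m]$. By \eqref{weak},
\[\dbar\tau_i=\phi_i+\sum_{m=1}^{2I}b_{im}\psi_m\]
for some constants $b_{im}$, and $\tau_i$ is smooth by elliptic regularity. Take the vectors $a$ that satisfy $\sum_ia_ib_{im}=0$ for all $m$, and put $\tau=\sum a_i\tau_i$.

(3) Choose $2I+1$ disjoint small coordinate discs in $\Omega\cap U$. In the $i$-th disc let $\mu_i$ be the section of $S_-$ represented by $\chi/z$, where $\chi$ is a cutoff equal to $1$ near the center $z=0$. Away from the center $\dbar\mu_i$ agrees with a smooth compactly supported form $\phi_i$. By (2), there are $a\ne0$ and a smooth $\tau\in L^2$ with $\dbar\tau=\sum a_i\phi_i$. The section $\sum a_i\mu_i-\tau$ is meromorphic. It is nonzero because it has a pole.

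(4) Take a coordinate disc in $B\cap\Omega\cap U$ centered at $p$. Let $\phi$ be represented by a radial function with compact support in this disc and with integral $1$. The mean value property gives $[\sigma,\phi]=f(p)$, so \eqref{estimate} is the claim.
\end{proof}

\section{Proof of the main theorem}

In this section we prove Theorem \ref{main}, and then Theorem \ref{stable}. We assume that $\Sigma$ is complete, is not holomorphic, and has finite index $I$.

The interior of an annular end is conformal to $\{1<|w|<R\}$ for some $R\in(1,\infty]$, with $|w|\to R$ at infinity in $\Sigma$. If $R=\infty$, the logarithmic cutoff shows that the end is parabolic. In either case there is $r\in(1,R)$ such that
\begin{equation}\label{tail}
\Omega=\{r<|w|<R\}\quad\text{is stable.}
\end{equation}
Otherwise we could find infinitely many normal fields with disjoint compact supports and negative second variation.

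\begin{prop}\label{hyperbolic}
Every annular end of $\Sigma$ has $R=\infty$.
\end{prop}

\begin{proof}
Suppose that $R<\infty$, and take $\Omega$ as in \eqref{tail}. Proposition \ref{consequences}(3) gives a nonzero meromorphic section $\mu$ of $S_-$ on $\Omega$. Choose $r<r_1<r_2<R$ so that all poles of $\mu$ lie in $\{|w|<r_1\}$. Let $\chi$ be a smooth function of $|w|$ which is $0$ for $|w|\le r_1$ and $1$ for $|w|\ge r_2$. Define
\[\tau_n=\chi\cdot\left(\frac w{r_2}\right)^{n}\mu,\qquad n=1,2,\dots,\]
and extend $\tau_n$ by zero to $\Sigma$.

Since $w$ is bounded, each $\tau_n$ lies in $L^2$. So it is admissible in $\Omega$ by Lemma \ref{cutoff}. Since $|w|\le r_2$ on the support of $d\chi$,
\[\cE(\tau_n)\le\frac14\int_\Omega|\nabla\chi|^2|\mu|^2\,dA ,\]
which is finite and independent of $n$.

Choose $p\in\Omega\cap U$ with $|w(p)|>r_2$ and $\mu(p)\ne0$. All the $\tau_n$ are holomorphic in $\{|w|>r_2\}$. By Proposition \ref{consequences}(4), applied to $S_-$, the sequence $|\tau_n(p)|$ is bounded. But $|\tau_n(p)|=(|w(p)|/r_2)^n|\mu(p)|$ tends to infinity.
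\end{proof}

\begin{prop}\label{bounded}
Every bounded holomorphic function on $\Sigma$ is constant.
\end{prop}

\begin{proof}
Let $w$ be bounded, holomorphic and nonconstant. Apply Proposition \ref{consequences}(3) with $\Omega=\Sigma$ to get a section $\mu$ with poles $q_1,\dots,q_l$. The sections
\[w^n\prod_{i=1}^l\big(w-w(q_i)\big)\,\mu,\qquad n=0,1,2,\dots,\]
are holomorphic, square integrable and linearly independent. They are admissible by Lemma \ref{cutoff}. This contradicts Proposition \ref{consequences}(1) for $S_-$.
\end{proof}

It remains to count the parabolic ends. As in \cite{Li}, each end contributes one solution of a linear equation, and the index limits the number of solutions.

\begin{prop}\label{count}
If $\Sigma$ has $k$ pairwise disjoint parabolic ends, then $k\le4I$.
\end{prop}

\begin{proof}
Let $E_1,\dots,E_k$ be the ends. The projections $c^1_-$ and $c^2_-$ of the standard basis to $S_-$ are holomorphic, and they satisfy $|c^1_-|^2+|c^2_-|^2=1$. Each $E_i$ has infinite area by Lemma \ref{area}. So one of the two projections, call it $\epsilon_i$, is not square integrable on $E_i$.

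Choose a smooth function $\chi_i$ on $\Sigma$ which is supported in the interior of $E_i$ and equals $1$ outside a compact subset of $E_i$. Since $\Sigma\setminus U$ is closed and discrete, we can arrange that $d\chi_i$ is supported in $U$. Put $\xi_i=\chi_i\epsilon_i$.

Apply Proposition \ref{consequences}(2) with $\Omega=\Sigma$ and $\phi_i=\dbar\xi_i$. We obtain a subspace $Z\subset\CC^k$ of dimension at least $k-2I$. For $a\in Z$ we obtain a smooth section $\tau_a\in L^2$, which we can choose linearly in $a$, such that
\[\zeta_a=\sum_ia_i\xi_i-\tau_a\]
is holomorphic. Each term is admissible by Lemma \ref{cutoff}, so $\zeta_a$ is admissible. If $a_i\ne0$, then $\zeta_a$ is not square integrable on $E_i$. Hence $a\mapsto\zeta_a$ is injective. Proposition \ref{consequences}(1) for $S_-$ now gives $k-2I\le2I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) is the contrapositive of Propositions \ref{hyperbolic} and \ref{bounded}. In part (2) we may assume that the index is finite. Then every annular end is parabolic by Proposition \ref{hyperbolic}, and Proposition \ref{count} applies.
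\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
If a surface with an annular end is not holomorphic, its index is positive by Theorem \ref{main}(2). A complete minimal surface in $\RR^4$ is noncompact, so it has an annular end if it has finite topology.

Suppose that $\Sigma$ has finite genus and countably many ends. Its space of ends is nonempty, compact, metrizable and countable, so the isolated points are dense in it by Baire's theorem. On a surface of finite genus, an isolated end has an annular representative.
\end{proof}

\begin{rema}
Theorem \ref{stable} contains the theorem of \cite{FCS,dCP,Po}. An oriented stable surface in $\RR^3$ has a stable universal cover, because it carries a positive Jacobi function. This cover is also stable in $\RR^4$, hence holomorphic. A holomorphic curve contained in a real hyperplane is a plane.
\end{rema}

\section{Finite index and finite total curvature}

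We now study the annular ends that remain after Proposition \ref{hyperbolic}.

\begin{prop}\label{puncture}
Let $\Sigma$ be complete, not holomorphic, and of finite index. Then every annular end of $\Sigma$ has finite total curvature.
\end{prop}

\begin{proof}
By Proposition \ref{hyperbolic} and \eqref{tail}, the end contains a stable set $\Omega=\{r<|w|<\infty\}$. If both $L_+$ and $L_-$ extend holomorphically to $w=\infty$, the total curvature of the end is finite by Lemma \ref{calculation}(3). So suppose that one of them, say $L_+$, has an essential singularity there. By Picard's theorem, there is a unit vector $c\in\CC^2$ such that the holomorphic spinor $c_+$ vanishes along a sequence of points tending to $w=\infty$. It does not vanish identically, since $L_+$ is not constant.

Fix $r<r_1<r_2$ and a cutoff $\chi$ as in the proof of Proposition \ref{hyperbolic}. Fix $p\in\Omega\cap U$ with $|w(p)|>r_2$ and $c_+(p)\ne0$. For each $n$, choose $n$ distinct zeros $w_1,\dots,w_n$ of $c_+$ so large that the polynomial
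\[P_n(w)=\prod_{i=1}^n\left(1-\frac w{w_i}\right)\]
satisfies $\frac12\le|P_n|\le2$ for $|w|\le|w(p)|$. Define
\[\sigma_n=\chi\cdot\frac{(w/r_2)^n}{P_n(w)}\,c_+ .\]

The zeros of $c_+$ cancel those of $P_n$, and $w^n/P_n$ is bounded near infinity. So $\sigma_n$ is smooth and bounded, and it is holomorphic for $|w|>r_2$. It is admissible in $\Omega$ by Lemma \ref{cutoff}. Moreover
\[\cE(\sigma_n)\le\int|\nabla\chi|^2\,dA,\qquad |\sigma_n(p)|\ge\frac12\left(\frac{|w(p)|}{r_2}\right)^n|c_+(p)| .\]
For large $n$ this contradicts Proposition \ref{consequences}(4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Holomorphic surfaces have index zero. Surfaces of finite total curvature have finite index by Lemma \ref{ftc}.

Conversely, suppose that $\Sigma$ has finite index and is not holomorphic. By Theorem \ref{main}(2), it has only finitely many isolated ends. These are dense in the space of ends, so they are all the ends. Thus $\Sigma$ is the union of a compact set and finitely many annular ends. Each of these has finite total curvature by Proposition \ref{puncture}.
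\end{proof}

\section{Covering stable surfaces and stable discs}

Both applications use only the simply connected case of Theorem \ref{stable}.

\begin{proof}[Proof of Corollary \ref{covering}]
Let $\widetilde\Sigma$ be the universal cover of $\Sigma$, and let $T\subset\widetilde\Sigma$ be a compact domain. Only finitely many nontrivial deck transformations $\gamma$ satisfy $\gamma T\cap T\ne\emptyset$. Since $\Sigma$ is noncompact, $\pi_1(\Sigma)$ is free and hence residually finite. So some subgroup of finite index contains none of these transformations. Then $T$ embeds in the corresponding finite cover of $\Sigma$, and its interior is stable. Hence $\widetilde\Sigma$ is stable. It is complete and diffeomorphic to a plane, so it is holomorphic by Theorem \ref{stable}. Therefore $\Sigma$ is holomorphic.

If a closed two-form calibrates $\Sigma$, then it calibrates every cover of $\Sigma$. By Stokes' theorem every cover is minimal and stable.
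\end{proof}

\begin{proof}[Proof of Corollary \ref{discs}]
Suppose that the statement fails for some $\epsilon$. We obtain surfaces $\Sigma_n$, points $p_n$ and radii $R_n\to\infty$ with $\kappa_+(p_n)\kappa_-(p_n)>\epsilon$. Each $\Sigma_n$ is simply connected and has $K\le0$. By the Gauss--Bonnet theorem it contains no geodesic loop or bigon. So the exponential map at $p_n$ is a diffeomorphism from the ball of radius $R_n$ onto $B_{R_n}(p_n)$.

The bound $|A|\le1$ gives interior bounds for all derivatives of $A$. After translations, a subsequence of the immersions $F_n\circ\exp_{p_n}$ therefore converges smoothly on compact sets to a complete minimal immersion of the plane. The limit is stable, since each of its compact domains is a smooth limit of stable domains. By Theorem \ref{stable} it is holomorphic. On the other hand $\kappa_+\kappa_-\ge\epsilon$ at the origin, which contradicts Lemma \ref{calculation}(4).
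\end{proof}

\appendix
\section{Two standard facts about complete minimal surfaces}

For completeness we recall the proofs of two facts used above.

\begin{lemm}\label{area}
Every end of a complete minimal surface in $\RR^4$ has infinite area.
\end{lemm}

\begin{proof}
Fix $p\in\Sigma$, and let $\rho$ be the intrinsic distance from $p$. The tangential part $Z$ of $F-F(p)$ satisfies $\Div Z=2$ and $|Z|\le\rho$. For every nonincreasing Lipschitz function $\varphi$ with compact support, integration by parts gives
\[2\int_\Sigma\varphi(\rho)\le-\int_\Sigma\rho\,\varphi'(\rho).\]
It follows that $r^{-2}|B_r(p)|$ is nondecreasing, so $|B_1(p)|\ge\pi$. An end is unbounded and has compact boundary, so it contains infinitely many disjoint balls of radius one.
\end{proof}

\begin{lemm}[cf.\ \cite{CT}]\label{ftc}
A complete oriented minimal surface of finite total curvature in $\RR^4$ has finite index.
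\end{lemm}

\begin{proof}
By the theorem of Chern and Osserman \cite{CO}, $\Sigma$ is conformal to a closed surface $\bar\Sigma$ with finitely many points removed, and its Gauss map extends holomorphically to $\bar\Sigma$. So the normal bundle extends to a smooth subbundle of $\bar\Sigma\times\RR^4$. The form $Q$ is conformally invariant. It is therefore the restriction of the quadratic form of a connection Laplacian with smooth potential on $\bar\Sigma$. Such an operator has finitely many negative eigenvalues.
\end{proof}

\end{document}
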